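\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Landau damping on compact manifolds and in billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landau damping of a confined plasma is usually derived from explicit formulas for free transport on a flat torus. We show that linear damping holds on every compact Riemannian manifold, with specular reflection if there is a boundary. Near a Maxwellian, or a more general decreasing equilibrium, the electric field of the linearized Vlasov--Poisson system converges to a static field. The limit vanishes for all data exactly when almost every trajectory equidistributes in space. For data that are regular in the speed, the $k$th time derivative of the field is $O(t^{-k})$, with a constant that depends on the geometry only through the spectral gap. For the nonlinear system we prove damping in the mean, uniformly in time, in dimensions two and three. We also construct solutions with Gaussian decay of the field on every closed manifold. The main tool is a Penrose estimate that needs no information about the geodesic flow beyond its homogeneity and reversibility.
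\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\ge2$ with smooth, possibly empty, boundary. Bounded smooth domains in $\R^n$ are included. We study the Vlasov--Poisson system
\begin{equation}\label{e:vp}
\partial_t f+Xf+E\cdot\nabla_v f=0,\qquad E=-\nabla\phi,\qquad -\Delta_g\phi=\rho_f-\frac1{|M|}\int_M\rho_f\,dx .
\end{equation}
Here $f(t,x,v)\ge0$ is a function on $TM$, $\rho_f=\int f\,dv$, and $X$ is the geodesic vector field. At the boundary the particles reflect specularly and $\phi$ obeys the Neumann condition.

Every radial profile $\mu(|v|)$ is a steady state. For the Maxwellian $\mu=(2\pi)^{-n/2}e^{-|v|^2/2}$, smooth solutions conserve the free energy
\begin{equation}\label{e:free}
\cF(f)=\int_{TM}\Bigl(f\log\frac f\mu-f+\mu\Bigr)dx\,dv+\frac12\int_M|E|^2\,dx .
\end{equation}
This keeps a small field small, but gives no decay.

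On a flat torus the field does decay, as Landau \cite{Landau} found for the linearized equation; see also \cite{Penrose,Degond}. Damped nonlinear solutions were constructed by Caglioti and Maffei \cite{CM} and by Hwang and Vel\'azquez \cite{HV}. Mouhot and Villani \cite{MV} proved damping for all small analytic perturbations, and the Gevrey theory was developed in \cite{BMM,GNR}. Some regularity is necessary, since Lin and Zeng \cite{LZ} found undamped waves arbitrarily close to equilibrium in low Sobolev norms.

These works use the flat geometry twice. The decay of the density under free transport is read off from a Fourier transform. The response of the plasma then splits into scalar equations, one for each Fourier mode. Neither step is available in a general container. The billiard flow may be periodic, chaotic, or a mixture of the two, and trajectories may refocus. Moreover, the flow couples different eigenfunctions of the Laplacian.

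The extensions known to us assume some other structure of the particle motion. Linear damping around inhomogeneous equilibria has been proved by spectral methods when the motion is integrable \cite{Despres,HRSS,Weder}. At the other extreme, Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} proved nonlinear exponential damping for Anosov geodesic flows, with a smooth interaction kernel and small data supported away from $v=0$. Here we make no assumption on the flow.

Write $v=r\theta$ with $r=|v|$, and let $\Phi_t$ be the billiard flow on $TM$, which is the geodesic flow if $\partial M=\emptyset$. For the linear theory, let $\mu(r)$ be a smooth profile tending to zero at infinity such that
\begin{equation}\label{e:mu}
w:=-\frac{\mu'(r)}r>0,\qquad |(r\partial_r)^jm(r)|\le C_j\langle r\rangle^{-4}\quad(j\ge0),\qquad\text{where } m:=|S^{n-1}|\,r^{n-1}w .
\end{equation}
The Maxwellian qualifies, and so does $\langle v\rangle^{-N}$ for $N\ge n+1$. The linearized equation is
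\begin{equation}\label{e:lin}
\partial_th+Xh+E\cdot\nabla_v\mu=0,\qquad h(0)=h_0,
\end{equation}
where $E$ is the field generated by $\rho_h$. It is wellposed in $L^2(w^{-1}dx\,dv)$; see Section~\ref{s:prelim}. We measure regularity in the speed alone:
\[
\|h\|_N=\sum_{j\le N}\|\langle v\rangle^n(v\cdot\nabla_v)^jh\|_{L^2(TM)} .
\]
Call $M$ \emph{equidistributing} if almost every unit speed trajectory, viewed as a curve in $M$, is equidistributed with respect to volume. This holds if the flow is ergodic, and also on flat tori. It fails on the round sphere and in the disc.

\begin{thm}\label{t:lin}
Assume \eqref{e:mu}, and let $h$ solve \eqref{e:lin} with $h_0\in L^2(w^{-1}dx\,dv)$.
\begin{itemize}
\item[(a)] There are a stationary solution $h_\infty$ of \eqref{e:lin}, with field $E_\infty$, and a function $h_+$ such that, as $t\to\infty$,
\[
\|E(t)-E_\infty\|_{L^2(M)}\to0,\qquad \|h(t)-h_\infty-h_+\circ\Phi_{-t}\|_{L^2(w^{-1}dx\,dv)}\to0 .
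\]
\item[(b)] The field $E_\infty$ vanishes for every $h_0$ if and only if $M$ is equidistributing.
\item[(c)] For every $k\ge1$ and $t>0$,
\begin{equation}\label{e:rate}
\|\partial_t^kE(t)\|_{L^2(M)}\le Ct^{-k}\|h_0\|_{k+2}.
\end{equation}
The constant depends only on $n$, $k$, $\mu$ and a lower bound for the first nonzero Neumann eigenvalue $\lambda_1$ of $M$.
\end{itemize}
\end{thm}

Thus plasma oscillations are damped in every geometry, and no regularity in position or direction is needed. The limit is given by formula \eqref{e:limit}. The exponent in \eqref{e:rate} cannot be raised with constants of this kind, as we show for $n=3$ in the appendix.

We turn to \eqref{e:vp} near the Maxwellian. A \emph{weak solution} is a bounded function $f\ge0$ with $f\in L^\infty_tL^1_{x,v}$ and $E\in L^\infty_tL^2_x$ such that
\begin{equation}\label{e:weak}
\int_0^\infty\!\!\int_{TM}f\,(\partial_t\Psi+X\Psi+E\cdot\nabla_v\Psi)\,dx\,dv\,dt=0
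\end{equation}
for every $\Psi\in C^1_c((0,\infty)\times TM)$ that is invariant under specular reflection over $\partial M$. The next result applies to any such solution obeying the natural bounds, so uniqueness plays no role.

\begin{thm}\label{t:mean}
Let $n\in\{2,3\}$ and let $\mu$ be the Maxwellian. Given $\delta,K>0$, there are $T,\varepsilon_0>0$ with the following property. Suppose that $0<\varepsilon\le\varepsilon_0$, and that $f$ is a weak solution with $f\le K$ and $\cF(f(t))\le\varepsilon^2$ for almost every $t$. Then for every interval $I\subset[0,\infty)$ of length $T$,
\begin{equation}\label{e:mean}
\frac1T\int_I\|E(t)-E_I\|_{L^2}^2\,dt\le\delta\varepsilon^2,\qquad E_I:=\frac1T\int_IE(t)\,dt .
\end{equation}
If $M$ is equidistributing, the same holds with $E_I$ replaced by $0$.
\end{thm}

Conservation of \eqref{e:free} alone gives \eqref{e:mean} with $\delta=2$. The theorem says that the oscillating field carries, on average, only a negligible part of the free energy, no matter how late the interval $I$ is. We do not prove that $E(t)$ converges for all small nonlinear perturbations. In this class it need not tend to zero even on a flat torus \cite{LZ}. Complete nonlinear damping does occur on every closed manifold, however.

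\begin{thm}\label{t:exact}
Let $\partial M=\emptyset$, let $\mu$ be the Maxwellian, and choose $\Lambda\ge1$ so that all sectional curvatures lie in $[-\Lambda^2,\Lambda^2]$. There is an infinite-dimensional space $\cA$ of bounded real functions on the unit tangent bundle with the following property. For each nonzero $a\in\cA$ and all small $\alpha>0$, equation \eqref{e:vp} has a weak solution on $[0,\infty)$ with
\[
0\le f\le Ce^{-|v|^2/4},\qquad \sup|f-\mu|\le C\alpha^{\frac1{n+1}},\qquad \|E(t)\|_{L^2}\le C\alpha e^{-2\Lambda^2t^2},
\]
and $f(t)\circ\Phi_t\to\mu+\alpha r^{n-1}e^{-r^2}a(x,\theta)$ in $L^2(TM)$. The field does not vanish identically on any half-line.
\end{thm}

All three theorems rest on the identity
\begin{equation}\label{e:hom}
\Phi_t(x,r\theta)=r\,\Phi_{rt}(x,\theta),
\end{equation}
where $r$ multiplies the velocity. An oscillation of frequency $\tau$ at unit speed has frequency $r\tau$ at speed $r$. It therefore cancels after integration in $r$, even when the unit speed flow is periodic. For free transport this observation is due to Kozlov and Treshchev \cite{KT}; Thomine \cite{Thomine} studies it under the name Keplerian shear. Jao \cite{Jao} uses the same homogeneity to obtain dispersion for the Schr\"odinger equation past conjugate points.

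The difficulty is to pass from free transport to the self-consistent field. The dielectric function is now an operator that we cannot diagonalize. We show that its quadratic form is an average of one fixed scalar function against a positive spectral measure. The numerical range then stays in a half-plane away from the origin, whatever that measure is. Differentiating \eqref{e:hom} turns this bound into symbol estimates in the time frequency, and these give \eqref{e:rate}. Theorem~\ref{t:mean} follows by compactness, with entropy bounds used as in the work of Bardos, Golse and Levermore \cite{BGL}. For Theorem~\ref{t:exact} we solve backward from infinity as in \cite{CM}, choosing final states that dephase faster than trajectories separate.

\textbf{Outline of paper}. Section~\ref{s:prelim} puts the linearized equation in self-adjoint form. Section~\ref{s:speed} estimates averages over the speed, and Section~\ref{s:penrose} proves the Penrose estimate. The three theorems are proved in Sections~\ref{s:lin}, \ref{s:mean} and~\ref{s:exact}. The appendix concerns the optimality of \eqref{e:rate}.

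\section{Preliminaries}\label{s:prelim}

\subsection{The billiard flow}

Almost every trajectory meets $\partial M$ only transversally, and only finitely often in bounded time. The resulting flow preserves Liouville measure \cite[Section 1.3]{SV}. Give the unit tangent bundle $SM$ the Liouville measure for which each fiber has mass one, and set $\cK=L^2(SM)$. By Stone's theorem there is a self-adjoint operator $A$ on $\cK$ with $e^{itA}a=a\circ\Phi_t$.

Let $\cV$ be the space of mean zero functions in $H^1(M)$, with norm $\|\psi\|_\cV=\|\nabla\psi\|_{L^2}$. The potential of a density $\rho$ is the element $\phi\in\cV$ such that $\langle\phi,\psi\rangle_\cV=\int\rho\bar\psi\,dx$ for all $\psi\in\cV$. Define $J:\cV\to\cK$ by $J\psi(x,\theta)=\psi(x)$. This map is compact, and $\|J\|=\lambda_1^{-1/2}$.

A smooth function $\psi$ is Lipschitz along trajectories, since reflections do not change the position. Its derivative along them is $\theta\cdot\nabla\psi$. By density, $J\cV$ lies in the domain of $A$ and
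\begin{equation}\label{e:AJ}
iAJ\psi=\theta\cdot\nabla\psi .
\end{equation}
Hence the spectral measure $\nu_\psi$ of $J\psi$ for $A$ satisfies
\begin{equation}\label{e:nu}
\nu_\psi(\R)=\|\psi\|_{L^2}^2\le\lambda_1^{-1}\|\psi\|_\cV^2,\qquad \int\tau^2\,d\nu_\psi(\tau)=\frac1n\|\psi\|_\cV^2 .
\end{equation}
The reversal $Ra(x,\theta)=a(x,-\theta)$ satisfies $Re^{itA}R=e^{-itA}$ and $RJ=J$. So $\nu_\psi$ is even.

\subsection{The linearized operator}

Put $h=wu$ and
\[
\cH=L^2(TM,w\,dx\,dv)=L^2((0,\infty),m\,dr;\cK).
\]
By \eqref{e:hom}, free transport is $u\mapsto u\circ\Phi_{-t}=e^{-itH}u$, where $H=rA$. Let $B:\cV\to\cH$ send $\psi$ to the function $J\psi$, constant in $r$. Then $B$ is compact, and the potential of $\rho_h$ is
\begin{equation}\label{e:pot}
\phi=B^*u=J^*\int_0^\infty m(r)u(r)\,dr .
\end{equation}
The operator $HB$ is bounded, by \eqref{e:AJ} and \eqref{e:mu}. Since $E\cdot\nabla_v\mu=w\,v\cdot\nabla\phi$, equation \eqref{e:lin} reads
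\[
\partial_tu=-iLu,\qquad L=H+HBB^*=HG,\qquad G=1+BB^* .
\]
The operator $L$ is self-adjoint for the equivalent inner product $\langle G\,\cdot,\cdot\rangle$. The corresponding norm is $\|u\|_G^2=\|u\|_\cH^2+\|B^*u\|_\cV^2$. By the solution of \eqref{e:lin} we mean $u(t)=e^{-itL}u_0$. Equivalently, $u$ is the unique locally bounded solution of
\begin{equation}\label{e:duh}
e^{itH}u(t)=u_0-i\int_0^te^{isH}HB\phi(s)\,ds,\qquad \phi=B^*u .
\end{equation}

For nonreal $z$ the resolvent identity is
\begin{equation}\label{e:res}
(L-z)^{-1}-(H-z)^{-1}=-H(H-z)^{-1}BB^*(L-z)^{-1}.
\end{equation}
Applying $B^*$ gives
\begin{equation}\label{e:diel}
D(z)B^*(L-z)^{-1}=B^*(H-z)^{-1},\qquad D(z):=1+B^*H(H-z)^{-1}B .
\end{equation}
We call $D(z):\cV\to\cV$ the dielectric operator.

\subsection{Kato smoothing}

We use the following form of a theorem of Kato \cite{Kato}; see \cite[Theorems XIII.25 and XIII.30]{RS}.

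\begin{prop}\label{p:kato}
Let $S$ be self-adjoint, let $Q$ be a bounded operator into another Hilbert space, and let $\Omega\subset\R$ be open. If $\|Q(S-z)^{-1}Q^*\|\le\Gamma$ whenever $\re z\in\Omega$ and $\im z>0$, then
\[
\int_\R\|Qe^{-itS}\mathbf 1_\Omega(S)u\|^2\,dt\le C\Gamma\|u\|^2
\]
with an absolute constant $C$.
\end{prop}

In Sections \ref{s:speed}--\ref{s:lin}, implicit constants depend only on $n$, $\mu$, the number of derivatives taken, and a fixed number $0<\lambda\le\lambda_1$.

\section{Averaging over speeds}\label{s:speed}

For $b:(0,\infty)\to\cK$ and $\im z>0$, define
\[
[b]^2=\int_0^\infty\bigl(\langle\log r\rangle^2\|b\|_\cK^2+\|r\partial_rb\|_\cK^2\bigr)\frac{dr}r,\qquad
I_z(b)=\int_0^\infty z(rA-z)^{-1}b(r)\,\frac{dr}r .
\]

\begin{lma}\label{l:speed}
There is an absolute constant $C$ such that $\|I_z(b)\|_\cK\le C[b]$. If $[b]$ and $[r\partial_rb]$ are finite, then
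\[
z\partial_zI_z(b)=I_z(r\partial_rb).
\]
\end{lma}

\begin{proof}
By the spectral theorem we may take $A$ to be multiplication by a real function $\tau$ on an $L^2$ space. By Fubini's theorem it is enough to prove the bound for scalar $b$ and fixed $\tau$. Cauchy--Schwarz gives $\int|b|\,dr/r\lesssim[b]$, which settles the case $\tau=0$. Otherwise put $y=z/\tau$, which is not real. We must show that
\[
\Bigl|\int_0^\infty\frac y{r-y}\,b(r)\,\frac{dr}r\Bigr|\lesssim[b].
\]

Outside the interval $Y=[|y|/2,2|y|]$, the kernel is at most $2$ in modulus. On $Y$ we use
\[
|b(|y|)|\lesssim[b],\qquad |b(r)-b(|y|)|\le[b]\,\bigl|\log(r/|y|)\bigr|^{1/2},\qquad |r-y|\ge\bigl|r-|y|\bigr| .
\]
The first two bounds are Sobolev embedding in the variable $\log r$. Replacing $b(r)$ by $b(|y|)$ on $Y$ thus costs at most a constant times $[b]\int_{1/2}^2|s-1|^{-1/2}ds$. It remains to bound
\[
\int_Y\frac y{r-y}\,\frac{dr}r=\int_Y\frac{dr}{r-y}-\log4 .
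\]
The imaginary part of the last integral has modulus at most $\pi$. Its real part is the logarithm of a ratio of two numbers in $[|y|/2,3|y|]$. This proves the estimate.

For real $s$, a change of variable gives $I_{e^sz}(b)=I_z(b(e^s\,\cdot))$. Differentiate at $s=0$. This is allowed because $I_z(b)$ is holomorphic in $z$, the map $I_z$ is bounded on $L^1(dr/r;\cK)$ for fixed $z$, and both $b$ and $r\partial_rb$ belong to that space.
\end{proof}

\begin{cor}\label{c:free}
For $\im z>0$ and $j\ge0$, with $h_0=wu_0$,
\begin{align}
\|(z\partial_z)^j\,zB^*(H-z)^{-1}u_0\|_\cV&\lesssim\|h_0\|_{j+1},\label{e:source}\\
\|(z\partial_z)^j\,zB^*(H-z)^{-1}B\|+\|(z\partial_z)^jD(z)\|&\lesssim1 .\label{e:Dsym}
\end{align}
\end{cor}

\begin{proof}
By \eqref{e:pot}, we have $zB^*(H-z)^{-1}u_0=J^*I_z(b)$ with $b=rmu_0=|S^{n-1}|r^nh_0$. Since $\langle\log r\rangle^2r^n\lesssim\langle r\rangle^{2n}$, polar coordinates give $[(r\partial_r)^jb]\lesssim\|h_0\|_{j+1}$. So \eqref{e:source} follows from the lemma.

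If $u_0=B\psi$, then $b=rm\,J\psi$, and \eqref{e:mu} gives $[(r\partial_r)^jb]\lesssim\|\psi\|_\cV$. This bounds the first term in \eqref{e:Dsym}. For the second, write $D(z)=1+B^*B+zB^*(H-z)^{-1}B$.
\end{proof}

\section{A Penrose estimate}\label{s:penrose}

We now invert the dielectric operator, uniformly up to the real axis.

\begin{prop}\label{p:penrose}
For $\im z>0$ the operator $D(z)$ is invertible, and $\|(z\partial_z)^jD(z)^{-1}\|\lesssim1$ for all $j\ge0$.
\end{prop}

\begin{proof}
The spectral theorem and the evenness of $\nu_\psi$ give
\begin{equation}\label{e:form}
\langle D(z)\psi,\psi\rangle_\cV-\|\psi\|_\cV^2=\iint\frac{r\tau}{r\tau-z}\,m(r)\,dr\,d\nu_\psi(\tau)
=\int_{\tau\ne0}\chi\Bigl(\frac z{|\tau|}\Bigr)d\nu_\psi(\tau),
\end{equation}
where
\[
\chi(y)=\int_0^\infty\frac{r^2m(r)}{r^2-y^2}\,dr=\frac12\int_\R\frac{p(r)}{r-y}\,dr,\qquad p(r)=r\,m(|r|).
\]
The function $\chi$ does not depend on $M$. By \eqref{e:mu} we have $p\in H^1(\R)$, so $\hat p\in L^1$. As $\chi(y)$ is a constant multiple of $\int_0^\infty\hat p(\xi)e^{iy\xi}d\xi$, it extends continuously to the closed upper half-plane and tends to zero at infinity.

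Consider the closed quadrant $\{\re y\ge0,\ \im y\ge0\}$.
\begin{itemize}
\item In its interior $\im y^2>0$, so $\im\chi(y)>0$.
\item For real $y>0$, the Plemelj formula gives $\im\chi(y)=\frac\pi2p(y)>0$.
\item On the imaginary axis, including the origin, $\chi(y)$ is real and positive.
\end{itemize}
The part of the quadrant where $\re\chi\le-\lambda/2$ is therefore compact and misses the imaginary axis. On it $\im\chi$ has a positive lower bound. Hence there is $\kappa=\kappa(n,\mu,\lambda)\ge0$ such that
\[
\re\chi+\kappa\im\chi\ge-\lambda/2
\]
on the whole quadrant.

Let $\re z\ge0$. Inserting this bound in \eqref{e:form} and using \eqref{e:nu}, we get
\[
(\re+\kappa\im)\langle D(z)\psi,\psi\rangle_\cV\ge\|\psi\|_\cV^2-\frac\lambda2\nu_\psi(\R)\ge\frac12\|\psi\|_\cV^2 .
\]
Replacing $z$ by $-\bar z$ conjugates \eqref{e:form}. So $|\langle D(z)\psi,\psi\rangle_\cV|\ge\|\psi\|_\cV^2/(2+2\kappa)$ throughout the upper half-plane. The Lax--Milgram lemma gives $\|D(z)^{-1}\|\le2+2\kappa$. The derivative bounds follow from \eqref{e:Dsym} by differentiating $DD^{-1}=1$.
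\end{proof}

\section{Linear damping}\label{s:lin}

In this section we prove Theorem~\ref{t:lin}. Write $u_0=u_\infty+u_c$, where $u_\infty\in\ker L$ and $u_c$ belongs to the $G$-orthogonal complement $\cH_c$ of $\ker L$. Set $\phi_\infty=B^*u_\infty$ and $h_\infty=wu_\infty$.

\begin{lma}\label{l:smooth}
Let $\sigma>0$, and let $S$ be either $H$ or $L$. Then
\[
\int_\R\|B^*e^{-itS}\mathbf 1_{\{|S|>\sigma\}}u\|_\cV^2\,dt\lesssim\sigma^{-1}\|u\|_\cH^2 .
\]
\end{lma}

\begin{proof}
For $S=H$, apply Proposition~\ref{p:kato} and \eqref{e:Dsym}. For $S=L$ we use the $G$-inner product, for which the adjoint of $B^*$ is $G^{-1}B=B(1+B^*B)^{-1}$. By \eqref{e:diel},
\[
B^*(L-z)^{-1}G^{-1}B=D(z)^{-1}\,B^*(H-z)^{-1}B\,(1+B^*B)^{-1}.
\]
This has norm $O(|z|^{-1})$ by \eqref{e:Dsym} and Proposition~\ref{p:penrose}. So Proposition~\ref{p:kato} applies again.
\end{proof}

\subsection{Convergence and scattering}

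The vectors whose $L$-spectral support is a compact subset of $\R\setminus\{0\}$ are dense in $\cH_c$. For such a vector $u$, the function $t\mapsto B^*e^{-itL}u$ is Lipschitz, and it is square integrable by Lemma~\ref{l:smooth}. Hence it tends to zero. By density,
\begin{equation}\label{e:decay}
\lim_{t\to\infty}\|B^*e^{-itL}u\|_\cV=0\quad\text{for all }u\in\cH_c .
\end{equation}
This proves that $E(t)\to E_\infty=-\nabla\phi_\infty$.

Next we claim that
\begin{equation}\label{e:fc}
(\beta(L)-\beta(H))e^{-itL}u\to0\quad\text{for all }u\in\cH_c,\ \beta\in C_0(\R).
\end{equation}
For $\beta(\omega)=(\omega-z)^{-1}$ with $z$ nonreal, this follows from \eqref{e:res} and from \eqref{e:decay} applied to $(L-z)^{-1}u$. Such functions span a dense subspace of $C_0(\R)$, which proves the claim.

Take $u$ in the dense class above, and choose $\beta\in C_c(\R\setminus\{0\})$ with $\beta(L)u=u$. By \eqref{e:fc} and \eqref{e:duh},
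\[
e^{itH}e^{-itL}u=\beta(H)u-i\int_0^te^{isH}H\beta(H)B\,(B^*e^{-isL}u)\,ds+o(1).
\]
The function $B^*e^{-isL}u$ belongs to $L^2(\R;\cV)$. The dual of Lemma~\ref{l:smooth} for $S=H$ therefore shows that the integral converges in $\cH$ as $t\to\infty$. By density, $u_+=\lim e^{itH}e^{-itL}u_c$ exists for every $u_0$. Taking $h_+=wu_+$ completes the proof of (a).

\subsection{The limiting field}

Let $P$ be the orthogonal projection of $\cH$ onto $\ker H$. It acts at each speed by averaging along the flow. Since $u_c$ lies in the closure of the range of $L=HG$, we have $Pu_\infty=Pu_0$. Since $Gu_\infty\in\ker H$, we have $(1-P)u_\infty=-(1-P)B\phi_\infty$. Add these identities and apply $B^*$ to get
\begin{equation}\label{e:limit}
\phi_\infty=\bigl(1+B^*(1-P)B\bigr)^{-1}B^*Pu_0 .
\end{equation}
So $\phi_\infty=0$ for all $u_0$ exactly when $PB=0$. By Birkhoff's theorem, this says that the time average of each mean zero function on $M$ vanishes along almost every trajectory. Testing with a countable dense family of smooth functions shows that this is equidistribution. This proves (b).

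\subsection{The decay rate}

For $\im z>0$ let
\[
F(z)=zB^*(L-z)^{-1}u_0=D(z)^{-1}zB^*(H-z)^{-1}u_0 .
\]
By \eqref{e:source} and Proposition~\ref{p:penrose},
\[
\|\partial_z^jF(z)\|_\cV\lesssim|z|^{-j}\|h_0\|_{j+1}.
\]
Also $\int_0^\infty e^{izt}\phi(t)\,dt=-iF(z)/z$. Up to a factor of modulus one, the Laplace transform of the distribution $t^{k+1}\partial_t^k(\mathbf 1_{\{t>0\}}\phi)$ is therefore $\partial_z^{k+1}(z^{k-1}F)$. By the Leibniz rule its norm is $O(|z|^{-2}\|h_0\|_{k+2})$, which is integrable on horizontal lines. So this distribution is a continuous function. For given $t>0$, inversion along the line $\im z=1/t$ yields
\[
t^{k+1}\|\partial_t^k\phi(t)\|_\cV\lesssim\|h_0\|_{k+2}\int_\R\frac{d\omega}{\omega^2+t^{-2}}=\pi t\,\|h_0\|_{k+2}.
\]
This is \eqref{e:rate}, and Theorem~\ref{t:lin} is proved. \qed

\medskip

The nonlinear argument needs a statement that is uniform over the data.

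\begin{cor}\label{c:mean}
For each $\delta>0$ there is $T>0$, depending on $M$, such that for all $u_0\in\cH$,
\[
\frac1T\int_0^T\|\phi(t)-\phi_\infty\|_\cV^2\,dt\le\delta\|u_0\|_G^2 .
\]
\end{cor}

\begin{proof}
Split $u_c$ according to whether $|L|\le\sigma$ or $|L|>\sigma$. By Lemma~\ref{l:smooth}, the left side is at most a constant times
\[
\bigl(\|B^*\mathbf 1_{\{0<|L|\le\sigma\}}\|^2+(\sigma T)^{-1}\bigr)\|u_0\|_G^2 .
\]
The projections are $G$-orthogonal and tend strongly to zero as $\sigma\to0$, and $B^*$ is compact. So the first term tends to zero with $\sigma$. Choose $\sigma$ small and then $T$ large.
\end{proof}

\section{Nonlinear damping in the mean}\label{s:mean}

We prove Theorem~\ref{t:mean}. Take $T$ from Corollary~\ref{c:mean} with $\delta/8$ in place of $\delta$. If no $\varepsilon_0$ works, there are $\varepsilon_j\to0$ and weak solutions $f_j$ that violate the conclusion. After a translation in time, the violation occurs on $[0,T]$. Let $\varepsilon_j\varphi_j$ be the potential of $f_j$, and put
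\[
q_j=\frac{\sqrt{f_j}-\sqrt\mu}{\varepsilon_j},\qquad u_j=\frac{2q_j}{\sqrt\mu},\qquad h_j=\frac{f_j-\mu}{\varepsilon_j}=\mu u_j+\varepsilon_jq_j^2 .
\]
Here $w=\mu$. The inequality $s\log s-s+1\ge(\sqrt s-1)^2$ gives, for almost every $t$,
\begin{equation}\label{e:bounds}
\|q_j\|_{L^2(TM)}\le1,\qquad \|u_j\|_\cH\le2,\qquad \|\varphi_j\|_\cV^2\le2 .
\end{equation}
Passing to a subsequence, $u_j$ converges weak-$*$ in $L^\infty(0,T;\cH)$ to some $u$. Set $\varphi=B^*u$.

\begin{lma}
Along a subsequence, $\varphi_j\to\varphi$ strongly in $L^2(0,T;\cV)$.
\end{lma}

\begin{proof}
Apply $sb\le s\log s-s+e^b$ with $s=f_j/\mu$ and $b=|v|^2/4$. This shows that $\int(1+|v|^2)f_j\,dx\,dv$ is uniformly bounded. Since
\[
\rho_{f_j}\le CKN^n+N^{-2}\int|v|^2f_j\,dv\quad\text{for every }N>0,
\]
optimizing in $N$ bounds $\rho_{f_j}$ in $L^{(n+2)/n}(M)$, and hence in $L^{5/3}(M)$.

The function $\sigma_j=\varepsilon_j^2\int q_j^2\,dv$ is at most $\rho_{f_j}+1$, and $\|\sigma_j\|_{L^1}\le\varepsilon_j^2$. H\"older's inequality gives
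\[
\|\sigma_j\|_{L^{6/5}}\le\|\sigma_j\|_{L^1}^{7/12}\|\sigma_j\|_{L^{5/3}}^{5/12}\le C\varepsilon_j^{7/6}.
\]
Now $\varphi_j-B^*u_j$ is the potential of $\sigma_j/\varepsilon_j$, and $\cV\subset L^6(M)$. Therefore
\begin{equation}\label{e:err}
\|\varphi_j-B^*u_j\|_{L^\infty\cV}\le C\varepsilon_j^{1/6}.
\end{equation}
In particular $\varphi_j\to\varphi$ weakly, and the values $\varphi_j(t)$ lie within $o(1)$ of a fixed compact subset of $\cV$.

For compactness in time, let $\psi\in\cV$ be smooth and test \eqref{e:weak} with $\eta(t)\psi(x)\zeta(|v|/N)$, where $\zeta$ is a cutoff equal to one near zero. The function $\int_{|v|\sim N}f_j\,dv$ is $O(N^n)$ in $L^\infty(M)$ and $O(N^{-2})$ in $L^1(M)$. So the force term is $O(N^{n/2-2})$, and it vanishes as $N\to\infty$. We obtain
\[
\Bigl|\frac d{dt}\langle\varphi_j,\psi\rangle_\cV\Bigr|=\Bigl|\int h_j\,v\cdot\nabla\bar\psi\,dx\,dv\Bigr|\le C_\psi\int|v||q_j|(\sqrt{f_j}+\sqrt\mu)\,dx\,dv\le C_\psi' .
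\]
Apply the Arzel\`a--Ascoli theorem to each coefficient of $\varphi_j$ in the basis of Neumann eigenfunctions. The tails of the expansion are uniformly small for large $j$, by \eqref{e:err} and the compactness of $B^*$. This proves strong convergence.
\end{proof}

\begin{lma}
There is $u_0\in\cH$ with $\|u_0\|_G^2\le6$ such that $u(t)=e^{-itL}u_0$ for almost every $t\in(0,T)$.
\end{lma}

\begin{proof}
Let $\Psi$ be a test function as in \eqref{e:weak}, supported in $0<t<T$. Its invariance under reflection gives $\iint\mu(\partial_t+X)\Psi=0$. Thus
\[
\iint h_j(\partial_t+X)\Psi=\iint f_j\,\nabla\varphi_j\cdot\nabla_v\Psi .
\]
By \eqref{e:bounds}, $\varepsilon_jq_j^2\to0$ in $L^1$. Since $f_j\le K$, we also have $f_j\to\mu$ in $L^2$. Passing to the limit and integrating by parts in $v$,
\begin{equation}\label{e:weaklin}
\iint\mu u\,(\partial_t+X)\Psi=\iint\mu\,(v\cdot\nabla\varphi)\Psi .
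\end{equation}

Let $O$ be the set of nonzero vectors whose trajectories meet $\partial M$ finitely often during $[0,T]$, always transversally, and not at time $0$ or $T$. This set is open and has full measure. For real $\Theta\in C_c^\infty(O)$ and $\eta\in C_c^\infty(0,T)$, take $\Psi=\eta(t)\,\Theta\circ\Phi_{-t}$, extended by zero. Transversality makes $\Psi$ smooth up to the boundary. It is invariant under reflection, and $(\partial_t+X)\Psi=\eta'\,\Theta\circ\Phi_{-t}$. Since $v\cdot\nabla\varphi=iHB\varphi$, identity \eqref{e:weaklin} becomes
\[
\frac d{dt}\langle e^{itH}u,\Theta\rangle_\cH=-i\langle e^{itH}HB\varphi,\Theta\rangle_\cH .
\]
Such $\Theta$ span a dense subspace of $\cH$, so $u$ satisfies \eqref{e:duh} for some $u_0$. The norm $\|u(t)\|_G^2=\|u(t)\|_\cH^2+\|\varphi(t)\|_\cV^2$ is constant in time, and it is at most $6$ by \eqref{e:bounds}.
\end{proof}

These lemmas and Corollary~\ref{c:mean} give
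\[
\lim_{j\to\infty}\frac1T\int_0^T\|\varphi_j-\varphi_\infty\|_\cV^2\,dt\le\frac{3\delta}4,
\]
where $\varphi_\infty$ is the limit \eqref{e:limit} for $u_0$. Replacing $\varphi_\infty$ by the time average of $\varphi_j$ can only decrease the integral. If $M$ is equidistributing, then $\varphi_\infty=0$. In either case we contradict the choice of $f_j$. This proves Theorem~\ref{t:mean}. \qed

\section{Solutions with Gaussian decay}\label{s:exact}

We now prove Theorem~\ref{t:exact}, so $M$ is closed and $\mu$ is the Maxwellian. Constants may depend on $M$ and $a$, but not on $\alpha$.

\subsection{The final states}

Let $\cA_0$ be the space of bounded real functions $a$ on $SM$ such that $Ra=a$ and the $A$-spectral support of $a$ lies in $\{|\tau|\ge5\Lambda\}$.

\begin{lma}
The space $J^*\cA_0$ is infinite-dimensional.
\end{lma}

\begin{proof}
Otherwise there is a nonzero real finite sum $\psi$ of eigenfunctions, with eigenvalues greater than $25n\Lambda^2$, that is orthogonal in $\cV$ to $J^*\cA_0$. By \eqref{e:nu}, the measure $\nu_\psi$ charges $\{|\tau|>5\Lambda\}$. Choose an even function $\beta\ge0$ in $C_c^\infty(\{|\tau|>5\Lambda\})$ with $\int\beta\,d\nu_\psi>0$. Then
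\[
a=\beta(A)J\psi=\frac1{2\pi}\int\hat\beta(s)\,(J\psi)\circ\Phi_s\,ds
\]
belongs to $\cA_0$, but $\langle J^*a,\psi\rangle_\cV=\int\beta\,d\nu_\psi\ne0$.
\end{proof}

Let $\cA$ be a linear complement in $\cA_0$ to the kernel of $J^*$. Fix $0\ne a\in\cA$ and put
\[
f_\infty=\mu+\alpha r^{n-1}e^{-r^2}a .
\]
For small $\alpha$ we have $0\le f_\infty\le2\mu$. Let $\phi^0(t)$ be the potential of $f_\infty\circ\Phi_{-t}$. Since $Ra=a$, the function $s\mapsto J^*e^{-isA}a$ is even. Hence
\begin{equation}\label{e:phi0}
\phi^0(t)=\frac{\alpha|S^{n-1}|}2\,J^*\int_\R r^{2n-2}e^{-r^2}e^{-itrA}a\,dr=\alpha J^*Q(tA)e^{-t^2A^2/4}a,
\end{equation}
where $Q$ is a polynomial with $Q(0)>0$. As $|Q(s)|e^{-s^2/4}\le Ce^{-s^2/8}$, the spectral support of $a$ gives
\begin{equation}\label{e:gauss}
\|\phi^0(t)\|_\cV\le C\alpha e^{-3\Lambda^2t^2}.
\end{equation}

\subsection{A backward estimate}

Let $C_0=2e^{1/2}(2\pi)^{-n/2}$. Then $2\mu(\max(r-1,0))\le C_0e^{-r^2/4}$ for all $r\ge0$.

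\begin{lma}\label{l:back}
Let $\mathcal E(s,x)$ be a force that is smooth in $x$ and piecewise continuous in $s$, and let $f$ be transported by $X+\mathcal E\cdot\nabla_v$. Suppose that $\mathcal E=0$ and $f(s)=f_\infty\circ\Phi_{-s}$ for large $s$, and that $0\le f(s)\le C_0e^{-r^2/4}$ for $s\ge t$. Then the potential $\phi$ of $f$ satisfies
\begin{equation}\label{e:back}
\|\phi(t)-\phi^0(t)\|_\cV\le C_1\int_t^\infty e^{2\Lambda^2(s-t)^2}\|\mathcal E(s)\|_{L^2}\,ds,
\end{equation}
where $C_1$ depends only on $M$ and $\Lambda$.
\end{lma}

\begin{proof}
For a smooth real $\psi\in\cV$, put $\psi_\ell(x,v)=\psi(\exp_x(-\ell v))$. Then $(\partial_\ell+X)\psi_\ell=0$. Differentiating $\int f(s)\psi_{s-t}\,dx\,dv$ in $s$ and integrating over $s\ge t$ gives
\[
\langle\phi^0(t)-\phi(t),\psi\rangle_\cV=\int_t^\infty\!\!\int f(s)\,\mathcal E(s)\cdot\nabla_v\psi_{s-t}\,dx\,dv\,ds .
\]
By the Jacobi equation, the differential of $\exp_x$ at a vector of length $\ell r$ has norm at most $e^{\Lambda\ell r}$. So
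\[
|\nabla_v\psi_\ell(x,r\theta)|\le\ell e^{\Lambda\ell r}|\nabla\psi|(\exp_x(-\ell r\theta)).
\]
For fixed $r$, apply Cauchy--Schwarz on $SM$ and use the invariance of Liouville measure. With $\ell=s-t$, the inner integral is at most
\[
C\,\|\mathcal E(s)\|_{L^2}\|\psi\|_\cV\;\ell\int_0^\infty e^{-r^2/4+\Lambda\ell r}r^{n-1}\,dr\le C_1e^{2\Lambda^2\ell^2}\|\mathcal E(s)\|_{L^2}\|\psi\|_\cV .\qedhere
\]
\end{proof}

\subsection{Construction of the solution}

Set $W(t)=e^{-2\Lambda^2t^2-2C_1t}$. Since $s^2\ge t^2+(s-t)^2$ for $s\ge t\ge0$,
\begin{equation}\label{e:W}
C_1\int_t^\infty e^{2\Lambda^2(s-t)^2}W(s)\,ds\le\frac12W(t).
\end{equation}
By \eqref{e:gauss}, there is $C_2$ with $\|\phi^0(t)\|_\cV\le C_2\alpha W(t)$ for $t\ge0$.

For each integer $j\ge1$ we define an approximate solution $f_j$, with potential $\phi_j$. For $t\ge j$ let $f_j(t)=f_\infty\circ\Phi_{-t}$ and $\mathcal E_j(t)=0$. For $t<j$, transport $f_j$ backward with the force
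\[
\mathcal E_j(t)=-\nabla e^{\Delta_g/j}\phi_j(t+1/j).
\]
Because of the delay, this defines $f_j$ explicitly in steps of length $1/j$. We claim that for small $\alpha$, uniformly in $j$ and $t\ge0$,
\begin{equation}\label{e:boot}
0\le f_j(t)\le C_0e^{-r^2/4},\qquad \|\phi_j(t)\|_\cV\le2C_2\alpha W(t).
\end{equation}

These bounds hold for $t\ge j$. Suppose they hold for $t\ge t_1$, and let $t\ge t_2:=\max(t_1-1/j,0)$. The heat semigroup is a contraction on $\cV$ and on $L^\infty$, and $W$ is decreasing. So $\|\mathcal E_j(t)\|_{L^2}\le2C_2\alpha W(t)$. The density is bounded, so elliptic regularity gives $\|\mathcal E_j(t)\|_{C^{1/2}}\le C$. By interpolation,
\[
\int_{t_2}^\infty\|\mathcal E_j(t)\|_{L^\infty}\,dt\le C\int_0^\infty(\alpha W(t))^{\frac1{n+1}}\,dt\le C\alpha^{\frac1{n+1}}\le1
\]
for small $\alpha$. The left side bounds the total change in the speed of any particle. This proves the first bound in \eqref{e:boot} for $t\ge t_2$, and also gives $|f_j-\mu|\le C\alpha^{1/(n+1)}$. The second bound now follows from \eqref{e:back} and \eqref{e:W}. So \eqref{e:boot} holds by induction.

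By \eqref{e:boot}, the current $\int vf_j\,dv$ is bounded. The continuity equation then shows that the fields $\nabla\phi_j$ are uniformly Lipschitz in time with values in $L^2$. They are also bounded in $C^{1/2}$. Along a subsequence, $-\nabla\phi_j$ and $\mathcal E_j$ therefore converge in $L^2$ to a common limit $E$, locally uniformly in time. The transport equation makes $f_j$ weakly equicontinuous in time, so we may also assume that $f_j(t)\rightharpoonup f(t)$ in $L^2$ for every $t$. The Gaussian bound lets us pass to the limit in the density. Thus $f$ is a weak solution of \eqref{e:vp} with field $E=-\nabla\phi$. It obeys the bounds stated in the theorem, and \eqref{e:back} holds with $\mathcal E=E$ by dominated convergence.

Let $\Theta\in C_c^\infty(TM)$. On bounded sets of velocities the derivative of $\Phi_s$ grows at most exponentially. Testing the equation for $f_j$ with $\Theta\circ\Phi_{-s}$ and letting $j\to\infty$, we find
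\[
\Bigl|\int(f(t)\circ\Phi_t-f_\infty)\,\Theta\,dx\,dv\Bigr|\le C_\Theta\int_t^\infty e^{C_\Theta s}W(s)\,ds\to0 .
\]
Also $\|f(t)\|_{L^2}\le\|f_\infty\|_{L^2}$, since each approximate flow preserves measure. Hence $f(t)\circ\Phi_t\to f_\infty$ strongly in $L^2$.

Finally, suppose that $E$ vanishes on a half-line. By \eqref{e:back}, so does $\phi^0$. Formula \eqref{e:phi0} shows that $\phi^0$ is real-analytic for $t>0$ and continuous at $t=0$. Then $0=\phi^0(0)=\alpha Q(0)J^*a$, which contradicts the choice of $\cA$. This proves Theorem~\ref{t:exact}. \qed

\section{Appendix: Optimality of the decay rate}

\begin{prop}
Let $n=3$, $k\ge1$, $N\ge k+2$ and $\eta>0$. There is no estimate
\[
\|\partial_t^kE(t)\|_{L^2}\le Ct^{-k-\eta}\|h_0\|_N\qquad(t\ge1)
\]
for \eqref{e:lin} in which $C$ depends on $M$ only through a lower bound for $\lambda_1$.
\end{prop}

\begin{proof}
Let $M=SO(3)$, and identify its Lie algebra with $\R^3$. For $|c|\le\frac12$, consider the left-invariant metric with moments of inertia $(1,1,(1+c)^{-1})$. These metrics have a common lower bound for $\lambda_1$. Their geodesics are the motions of a symmetric top,
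\[
\gamma(t)=x\exp(t\xi)\exp(tc\,\xi_3e_3),\qquad x\in SO(3),\ \xi\in\R^3 .
\]
Let $\psi(x)=xe_1\cdot e_1$, which has mean zero. The function $\psi(\gamma(t))$ is a trigonometric polynomial with frequencies among $l|\xi|\pm c\,\xi_3$, where $l\in\{0,\pm1\}$. If $c\ne0$, these are nonzero for almost every $\xi$, so $PB\psi=0$. If $c=0$, the time average is $(x\xi\cdot e_1)\xi_1/|\xi|^2$, so $PB\psi\ne0$.

Take $h_0=\zeta(r)\psi(x)$, with $0\le\zeta\in C_c^\infty(0,\infty)$ not identically zero, and let $\phi_c(t)$ be the resulting potential. By \eqref{e:limit}, its limit is zero for $c\ne0$. It is nonzero for $c=0$, because $\langle B^*Pu_0,\psi\rangle_\cV$ is then a positive multiple of $\|PB\psi\|_\cH^2$.

Suppose the estimate holds. The derivatives of $\phi_c$ of orders $1,\dots,k-1$ tend to zero by \eqref{e:rate}. Integrating $k$ times from infinity gives
\[
\|\phi_c(t)\|_\cV\le Ct^{-\eta}\qquad(t\ge1,\ 0<|c|\le\tfrac12).
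\]
Identify the unit tangent bundles by left-invariant orthonormal frames. Their Liouville measures then agree up to constants tending to one as $c\to0$. The groups $e^{itH}$ converge strongly, locally uniformly in $t$, and the operators $B^*$ and $HB$ converge in norm. Iterating \eqref{e:duh} shows that $\phi_c(t)\to\phi_0(t)$ for each $t$. So the last bound holds for $c=0$ as well. This is impossible, since $\phi_0(t)$ has a nonzero limit.
\end{proof}

\end{document}
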